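# Wigner crystallization in one dimension: sharp thresholds for classical and quantum jellium

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine when one-dimensional jellium breaks translation symmetry, for convex pair potentials with a tail of Riesz type $|x|^{-s}$, $s>-1$. At positive temperature, classical or quantum, it does so if and only if $s<0$. The fermionic ground state does so if and only if $s<1$. There is no restriction on density, coupling or temperature. In the remaining long-range cases we find the exact asymptotic charge variance and prove a central limit theorem. For the Coulomb interaction $1/|x|$, this proves at every density the $\sqrt{\log R}$ fluctuation law underlying Schulz's one-dimensional Wigner crystal.

## 1. Introduction

Ducatez [Du], like most rigorous work on one-dimensional jellium, treats the potential $-|x|$. The force is then independent of distance, so the ordered particles form a Markov chain and transfer operators apply. This structure is lost for other long-range forces, including the logarithmic one mentioned in [Du] and the physical Coulomb force. We address the underlying question: for which interactions, densities and temperatures does the gas crystallize?

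### 1.1 The model

Let $v\in C^2(0,\infty)$ and $w=v''$. We assume:

**(A)** $w$ is positive and nonincreasing, $\sup_r w(r)/w(2r)<\infty$, and $w(r)\sim g\,r^{-s-2}$ as $r\to\infty$, for some $g>0$ and $s>-1$.

This includes the Riesz potentials $\operatorname{sgn}(s)r^{-s}$ and the potential $-\log r$ (where $s=0$). It also includes the Coulomb interaction in a quantum wire with transverse probability density $\varrho\in H^1(\mathbb R^2)$:
$$v(r)=\frac{e^2}{2\pi}\int_{\mathbb R^2}|\hat\varrho(p)|^2e^{-|p|r}\frac{dp}{|p|},\qquad s=1,\quad g=2e^2 .$$

Place an odd number $N\ge3$ of particles on $\mathbb R/N\mathbb Z$. By scaling, unit density and unit mass are no restriction. The periodic jellium potential $V$ is the even $N$-periodic function with
$$V''(r)=\sum_{m\in\mathbb Z}w(|r+mN|),\qquad 0<r<N.$$
The uniform background only affects the additive constant. We fix that constant so that $U=\sum_{i<j}V(x_i-x_j)$ vanishes on equally spaced configurations. With $\beta=1/T$, we consider two cases.

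* **Classical** ($\hbar=0$, $T>0$): the position density is proportional to $e^{-\beta U}$.
* **Quantum** ($\hbar>0$, $T\ge0$): we take the Gibbs state, or at $T=0$ the ground state, of the form sum $H=-\frac{\hbar^2}{2}\Delta+U$ on antisymmetric functions.

Extend the positions periodically to a configuration $\mathcal X=\{\dots<x_j<x_{j+1}<\dots\}\subset\mathbb R$, and call its law $P_N$. We will see that $(P_N)$ is tight. Throughout, $P$ is any limit point. It is translation invariant.

A function is *tail-measurable* if, for every $L$, it is almost surely a function of $\mathcal X\setminus[-L,L]$. Let $\mathcal N_R$ be the number of points in $(0,R]$, and define the order parameters
$$O_{N,m}=\frac1N\sum_{j=1}^N\exp\Big(2\pi i\,\frac{x_{j+1}+\dots+x_{j+m}}m\Big).$$

### 1.2 Results

**Theorem 1 (phase diagram).** Assume (A).

**(a) Crystal.** Suppose $T>0$ and $s<0$, or $T=0$ and $s<1$. Then $P$ is the law of $\{j+\theta+u_j:j\in\mathbb Z\}$. Here $\theta$ is uniform on $[0,1)$ and independent of a centered stationary sequence $u$, with $\mathbb Eu_0^2<\infty$ and $\mathbb Eu_0u_n\to0$.

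The phase $\theta$ is a tail-measurable function of $\mathcal X$. Thus $P=\int_0^1P^\theta d\theta$, where the $P^\theta$ are mutually singular translates of one state of minimal period $1$. Moreover,
$$\lim_{m\to\infty}\liminf_{N\to\infty}\mathbb E|O_{N,m}|=1 .$$
If $v$ is multiplied by a sufficiently large constant, then also $\liminf_N\mathbb E|O_{N,1}|>0$.

**(b) No crystal.** Suppose $T>0$ and $s\ge0$, or $T=0$ and $s\ge1$. Then every tail-measurable function in $L^2(P)$ is translation invariant. Translations have no eigenfunction of nonzero frequency in $L^2(P)$, so no observable has a Bragg peak.

To describe the fluctuations, define
$$\omega(k)^2=2\sum_{n\ge1}w(n)(1-\cos kn),\qquad \gamma(\lambda)=\frac{\hbar}{2\sqrt\lambda}\coth\frac{\hbar\sqrt\lambda}{2T},$$
$$G(k)=\gamma(\omega(k)^2),\qquad \mathcal D(R)=\frac1\pi\int_{-\pi}^{\pi}(1-\cos kR)\,G(k)\,dk .$$
We read $\gamma(\lambda)=T/\lambda$ if $\hbar=0$, and $\gamma(\lambda)=\hbar/(2\sqrt\lambda)$ if $T=0$.

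**Theorem 2 (fluctuations).** In case (a), $\sup_R\operatorname{Var}_P\mathcal N_R<\infty$. In case (b), $\operatorname{Var}_P\mathcal N_R\asymp\mathcal D(R)$ as $R\to\infty$. In case (b) with $s\le1$,
$$\operatorname{Var}_P\mathcal N_R\sim\mathcal D(R),\qquad \frac{\mathcal N_R-R}{\sqrt{\mathcal D(R)}}\ \Longrightarrow\ \text{a standard Gaussian}.$$

Explicitly:

| Tail exponent | Variance at $T>0$ | Variance at $T=0$ |
|---|---|---|
| $-1<s<0$ | bounded | bounded |
| $s=0$ | $\sim\frac{2T}{\pi^2g}\log R$ | bounded |
| $0<s<1$ | $\sim\frac{(1+s)T\cot(\pi s/2)}{\pi g}R^s$ | bounded |
| $s=1$ | $\sim\frac{T}{g}\frac{R}{\log R}$ | $\sim\frac{2\hbar}{\pi\sqrt g}\sqrt{\log R}$ |
| $s>1$ | $\asymp R$ | $\asymp\log R$ |

In physical units, the ground state of a spin-polarized Coulomb wire with Bohr radius $a_B$ and **any** density $\rho$ therefore has Gaussian charge fluctuations with
$$\operatorname{Var}\mathcal N_R\sim\frac1\pi\sqrt{2\rho\,a_B\log R}.$$

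### 1.3 Previous results and what is new

The literature is cited from memory.

* For $-|x|$, that is $s=-1$, crystallization is due to Kunz [Ku], Brascamp–Lieb [BL1] and Aizenman–Martin [AM]. Jansen–Jung [JJ] treated the quantum model at all densities. Ducatez [Du] proved clustering and analyticity for inhomogeneous backgrounds.
* Aizenman–Goldstein–Lebowitz [AGL] showed that bounded charge fluctuations force symmetry breaking. Dereudre–Digneaux [DD] obtained symmetry breaking for classical Riesz gases with $-2<s\le-1$.
* The phase diagram for $-1<s<0$ is left open in Lewin's review [Lew]. Lelotte's simulations [Lel] suggested that the crystal melts at a finite temperature.
* For the classical pure Riesz potentials, Gaussian number fluctuations are known for $s=0$ [Ki, KVV] and for $0<s<1$ [Bou]. Boursier also proved decay of correlations in the latter range. Absence of order for short-range forces is classical [Me, FP].
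* Schulz [Sc] predicted the Coulomb ground-state behaviour by bosonization. The rigorous results I know for interacting one-dimensional Fermi gases concern solvable models or short-range forces.

To my knowledge, three things are new.

1. Theorem 1(a) is new throughout its range. In particular, translation symmetry is never restored by heating when $-1<s<0$, and the ground state of the quantum log gas is a crystal at every density.
2. Both thresholds are shown to be sharp, in the quantum model as well as the classical one.
3. The exact quantum fluctuation laws are new, including the Coulomb law. They need no small parameter and depend only on the tail of the potential.

The background here is uniform and the fermions are spinless. I do not prove uniqueness of $P$, or Schulz's pointwise asymptotics for the pair correlation. At weak coupling, order is detected by $O_{N,m}$ with a large fixed $m$. I do not prove that $m=1$ suffices there.

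### 1.4 Method

We bound the gas from both sides by the same harmonic crystal.

The upper bound uses convexity in the ordered coordinates, as in [BL1, Bou]. This convexity is not uniform. We handle that with an electrical-network argument, related to one in [MP], which gives a self-consistent inequality.

The lower bound is a Fisher-information version of the arguments of Mermin [Me] and Pitaevskii–Stringari [PS]. A spectral Jensen inequality, in the spirit of [DLS], makes it sharp. When the two bounds match, Stein's identity gives the central limit theorem.

## 2. Preliminaries

Constants may depend on $v,\hbar,T$, but not on $N$ unless indicated. Put $\mathcal B_N=\{k\in\frac{2\pi}N\mathbb Z:0<|k|<\pi\}$.

### 2.1 Harmonic quantities

Comparing the sum defining $\omega$ with an integral gives, as $k\to0$,
$$\omega^2\sim\frac{\pi g\,|k|^{1+s}}{\Gamma(s+2)\cos(\pi s/2)}\ \ (s<1),\qquad \omega^2\sim gk^2\log\frac1{|k|}\ \ (s=1),\qquad \omega^2\asymp k^2\ \ (s>1).\tag{1}$$
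We have $G\sim T/\omega^2$ if $T>0$, and $G=\hbar/(2\omega)$ if $T=0$. So case (a) is exactly the case $\int_{-\pi}^\pi G<\infty$. Inserting (1) in $\mathcal D$ gives the entries of the table.

The expansion $y\tanh y=\sum_{l\ge0}2y^2/(y^2+\pi^2(l+\frac12)^2)$ shows that $1/\gamma$ is increasing and concave, and vanishes at $0$. Since also $\omega^2\ge ck^2$ on $[-\pi,\pi]$,
$$\gamma(\lambda/a)\le a\gamma(\lambda)\quad(a\ge1),\qquad \omega^2G\le C,\qquad G\le Ck^{-2}\quad(|k|\le\pi).\tag{2}$$

Call $\kappa:[-\pi,\pi]\to[1,\infty)$ *admissible* if it is even, continuous and independent of $N$, with $\kappa(0)=1$ when $s\le1$. We will use that $k^2=o(\omega^2)$ when $s\le1$.

### 2.2 Ordered coordinates

Every configuration of distinct points can be written uniquely as $x_j=j+\theta+u_j$, with $\theta\in[0,1)$ and $u$ in the bounded open simplex
$$K=\Big\{u\in\mathbb R^{\mathbb Z/N\mathbb Z}:\ \sum_ju_j=0,\ \ u_{j+1}-u_j>-1\Big\}.$$
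Relabelling acts by $(\theta,u)\mapsto(\theta+1,Su)$, where $(Su)_j=u_{j+1}$.

The energy depends only on $u$ and is $S$-invariant. For $N$-periodic $h$, the definition of $V$ gives
$$U''[h,h]=\sum_{j=1}^N\sum_{n\ge1}w(x_{j+n}-x_j)(h_{j+n}-h_j)^2.\tag{3}$$
By symmetry $u=0$ is a critical point. Taylor's formula therefore gives
$$U=\sum_{j=1}^N\sum_{n\ge1}Q_n(x_{j+n}-x_j),\qquad Q_n(r)=\int_n^r(r-t)w(t)\,dt\ge0.\tag{4}$$

Under $P_N$, the phase $\theta$ is uniform and independent of $u$. We now identify the law $\mu$ of $u$. Classically, $\mu\propto e^{-\beta U}1_K\,du$.

In the quantum case, cyclic permutations are even because $N$ is odd. Antisymmetric wave functions thus correspond to relabelling-invariant functions on $\mathbb R\times K$ with Dirichlet boundary conditions, and
$$H=-\frac{\hbar^2}{2N}\partial_\theta^2+H_K,\qquad H_K=-\frac{\hbar^2}2\Delta_K^{\rm Dir}+U.$$
At $T=0$ the ground state is unique, and $\mu$ is the square of the positive ground state of $H_K$. At $T>0$, the method of images shows that the position density is proportional to
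$$\sum_{b\in\mathbb Z}e^{-Nb^2/(2\beta\hbar^2)}\,e^{-\beta H_K}(u,S^bu).$$
Hence $\mu$ is a mixture of the probability measures $\mu_b\propto e^{-\beta H_K}(u,S^bu)\,du$.

A *sector* means one of the $\mu_b$ if $\hbar,T>0$, and $\mu$ itself otherwise. Every sector is $S$-invariant, so $\mathbb Eu_j=0$ in every sector. Set
$$X_n=x_n-x_0,\qquad Y_n=X_n-n,\qquad \hat u(k)=N^{-1/2}\sum_{j=1}^Ne^{-ikj}u_j .$$

## 3. The upper bound

We use two standard facts about a probability measure $e^{-W}dx$ on an open convex set.

* **Brascamp–Lieb** [BL2, BoL]. If $W\in C^2$ and $W''>0$, then $\operatorname{Var}\langle a,x\rangle\le\mathbb E\langle a,(W'')^{-1}a\rangle$.
* **Borell** [Bor]. If $W$ is convex and $f$ is affine, then for $p\ge1$, with universal constants,
$$\|f\|_p\le C_p\|f\|_1.\tag{5}$$

**Lemma 3.** Suppose $W''(x)[h,h]=\sum_ec_e(x)\ell_e(h)^2$, with fixed linear forms $\ell_e$ and $c_e>0$. Put $\bar c_e=1/\mathbb E[1/c_e]$, and suppose $\bar A[h,h]=\sum_e\bar c_e\ell_e(h)^2$ is finite and positive definite. Then $\operatorname{Cov}(x)\le\bar A^{-1}$.

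*Proof.* Let $z=\bar A^{-1}a$. By Cauchy–Schwarz,
$$\langle a,h\rangle^2=\Big(\sum_e\bar c_e\ell_e(z)\ell_e(h)\Big)^2\le W''(x)[h,h]\sum_e\frac{\bar c_e^2\ell_e(z)^2}{c_e(x)}.$$
Taking $h=W''(x)^{-1}a$ bounds $\langle a,W''(x)^{-1}a\rangle$ by the last sum. That sum has expectation $\bar A[z,z]=\langle a,\bar A^{-1}a\rangle$. Apply Brascamp–Lieb. ∎

**Lemma 4 (self-consistent bound).** Every sector $\nu$ satisfies (5). For $k\in\mathcal B_N$, it also satisfies
$$\mathbb E_\nu|\hat u(k)|^2\le\gamma(\lambda_\nu(k)),\qquad \lambda_\nu(k)=2\sum_{n\ge1}\frac{1-\cos kn}{\mathbb E_\nu[1/w(X_n)]}.\tag{6}$$

*Proof.* The classical case follows from (3) and Lemma 3, since $\bar A$ is diagonal in Fourier space with eigenvalues $\beta\lambda_\nu(k)$.

For the quantum case, fix $N$. Since $|X_n-n|\le N$ on $K$, both sides of (5) and (6) are continuous in $\nu$ for total variation.

Let $T>0$, $b\in\mathbb Z$ and $\tau=\beta/M$. On $K^M$, consider the probability density proportional to $e^{-W}$, where
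$$W=\sum_{m=0}^{M-1}\Big(\frac{|u^{m+1}-u^m|^2}{2\hbar^2\tau}+\tau U(u^m)\Big),\qquad u^M:=S^bu^0 .$$
The function $W$ is convex. It is invariant under $S$ and under $(u^0,\dots,u^{M-1})\mapsto(u^1,\dots,u^M)$. So all the $u^m$ have the same $S$-invariant law $\nu_M$, and this law satisfies (5).

By the Feynman–Kac formula and bounded convergence, $\nu_M\to\mu_b$ in total variation. Indeed, a Brownian bridge with endpoints in the polytope $K$ almost surely either stays in $K$ or leaves $\bar K$. In the first case the Riemann sums of $U\ge0$ converge. In the second, the discretized path leaves $K$ for all large $M$.

Apply Lemma 3 to $W$. The eigenvectors of $\bar A$ are $e^{i(kj+\phi m)}$, with $k\in\mathcal B_N$ and $e^{iM\phi}=e^{ikb}$. Therefore
$$\mathbb E_{\nu_M}|\hat u(k)|^2\le\frac1M\sum_\phi\Big(\frac{2-2\cos\phi}{\hbar^2\tau}+\tau\lambda_{\nu_M}(k)\Big)^{-1}.$$
Write $\lambda=\lambda_{\mu_b}(k)$. By dominated convergence, the right side tends to
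$$\frac1\beta\sum_{l\in\mathbb Z}\Big(\frac{(2\pi l+kb)^2}{\hbar^2\beta^2}+\lambda\Big)^{-1}=\frac{\hbar}{2\sqrt\lambda}\,\frac{\sinh(\beta\hbar\sqrt\lambda)}{\cosh(\beta\hbar\sqrt\lambda)-\cos kb}\le\gamma(\lambda).$$

Finally, as $\beta\to\infty$, the measure $\mu_0$ converges in total variation to the ground-state law. This gives the case $T=0$. ∎

**Proposition 5.** There is an admissible $\kappa$ such that, in every sector and hence under $\mu$,
$$\mathbb E|\hat u(k)|^2\le\min(C_0,\kappa(k))\,G(k),\qquad \|Y_n\|_p\le C_p\sqrt n .\tag{7}$$
The constant $C_0$ depends only on $v$, and is unchanged when $v$ is multiplied by a constant.

*Proof.* The variable $X_n$ is affine in $u$, positive, and has mean exactly $n$. So (5) gives $\|X_n\|_p\le C_pn$. By (A), $1/w(r)\le C(1+r)^{s+2}$. Hence
$$\frac{w(n)}{w(X_n)}\le C\Big(1+\frac{X_n}n\Big)^{s+2}$$
is bounded in $L^2$ by some $C_0\ge1$, uniformly in $n$, $N$ and $\nu$. It follows that $\lambda_\nu\ge\omega^2/C_0$. By (6) and (2), $\mathbb E_\nu|\hat u(k)|^2\le C_0G(k)$.

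Parseval's identity now gives
$$\mathbb E_\nu Y_n^2=\frac2N\sum_{k\in\mathcal B_N}(1-\cos kn)\,\mathbb E_\nu|\hat u(k)|^2\le\frac CN\sum_{k\in\mathcal B_N}\min(n^2,k^{-2})\le Cn.\tag{8}$$
With (5), this proves the bound on $\|Y_n\|_p$.

In particular $X_n/n\to1$ in probability, uniformly in $N$ and $\nu$. By (A) and the $L^2$ bound above, $\mathbb E_\nu[w(n)/w(X_n)]\to1$ uniformly. Thus, for every $\varepsilon>0$,
$$\lambda_\nu(k)\ge(1-\varepsilon)\omega(k)^2-C_\varepsilon k^2.$$
Together with $\lambda_\nu\ge\omega^2/C_0$, this gives $\lambda_\nu\ge\omega^2/\kappa$ for an admissible $\kappa$. Apply (6) and (2) again. ∎

We next pass from spacings to particle numbers.

**Lemma 6.** All moments of $\mathcal N_1$ are bounded uniformly in $N$. For integers $R\ge1$ and every $\varepsilon>0$,
$$\operatorname{Var}\mathcal N_R\le(1+\varepsilon)\,\mathbb EY_R^2+C_\varepsilon.\tag{9}$$

*Proof.* For $n\ge0$, the quantity $(\mathcal N_R-n)_+$ counts the indices $j$ with $x_j,x_{j+n}\in(0,R]$. Averaging over $\theta$ and using $S$-invariance gives the first identity below. The second follows because $\mathbb E\mathcal N_R=R$ and $\mathbb EX_n=n$:
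$$\mathbb E(\mathcal N_R-n)_+=\mathbb E(R-X_n)_+,\qquad \mathbb E(n-\mathcal N_R)_+=\mathbb E(X_n-R)_+ .$$
So $\mathbb E(\mathcal N_1-n)_+\le\mathbb P(|Y_n|\ge n-1)$, which decays faster than any power by (7). This proves the moment bounds.

For an integer $y$ we have $y^2=|y|+2\sum_{l\ge1}(|y|-l)_+$. Therefore
$$\operatorname{Var}\mathcal N_R=\mathbb E|Y_R|+2\sum_{l\ge1}\mathbb E(-Y_{R+l}-l)_++2\sum_{l=1}^R\mathbb E(Y_{R-l}-l)_+ .$$
For $0<\delta<1$,
$$(\mp Y_{R\pm l}-l)_+\le(\mp Y_R-(1-\delta)l)_++(|Y_{R\pm l}-Y_R|-\delta l)_+ .$$
The first terms contribute at most $\mathbb EY_R^2/(1-\delta)$ in total. The variable $|Y_{R\pm l}-Y_R|$ has the law of $|Y_l|$, so the second terms contribute at most $4\sum_l(\delta l)^{-5}\mathbb EY_l^6\le C_\delta$. Finally, $\mathbb E|Y_R|\le\delta\mathbb EY_R^2+C_\delta$. ∎

Consequently $(P_N)$ is tight, and moments of local counts converge along every convergent subsequence.

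## 4. The lower bound

For a smooth periodic function $\xi$, put $D_\xi=\sum_{j=1}^N\xi(x_j)\partial_j$. The next result bounds the cost of deforming the gas along $\xi$.

**Proposition 7.** There are an admissible $\kappa$ and a constant $C$ with the following property. Put $I(k)=\kappa(k)/G(k)$ for $0<|k|\le\pi$, and $I(k)=Ck^4$ for $|k|>\pi$. For every smooth $N$-periodic $\xi=\sum_k\xi_ke^{ikx}$ there is $\sigma_\xi\in L^2(P_N)$ such that, for all smooth symmetric $B$,
$$\mathbb E\,D_\xi B=\mathbb E\,\sigma_\xi B,\qquad \mathbb E|\sigma_\xi|^2\le N\sum_{k\ne0}|\xi_k|^2I(k).\tag{10}$$

*Proof.* **Step 1: the mean energy is at most $CN$.**

By (4), $U\le CN$ whenever all $|x_j-j|\le\frac14$. A Slater determinant of bumps in these intervals shows that the ground-state energy is at most $CN$.

For $T>0$ it follows that the partition function satisfies $Z(\beta)\ge e^{-CN}$. Classically the same bound holds for $Z=\frac1{N!}\int e^{-\beta U}$. Since $U\ge0$, comparison with free particles gives $Z(\beta/2)\le(CN)^N/N!\le e^{C'N}$. By Jensen's inequality, the mean energy is at most $\frac2\beta\log\frac{Z(\beta/2)}{Z(\beta)}\le CN$.

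In particular, the quantum kinetic energy is at most $CN$, and in all cases
$$\sum_{n\ge1}\mathbb E\,Q_n(X_n)\le C.\tag{11}$$

**Step 2: the mean stiffness.** We claim that, for all real $k$ and all $\varepsilon>0$,
$$\Omega(k):=2\sum_{n\ge1}\mathbb E\big[w(X_n)(1-\cos kX_n)\big]\le(1+\varepsilon)\omega(k)^2+C_\varepsilon k^2.\tag{12}$$
Let $0<\delta\le\frac12$. If $r\le(1-\delta)n$, then (A) gives
$$Q_n(r)\ge\int_r^{(1+\delta)r}(t-r)w(t)\,dt\ge c\,\delta^2r^2w(r).\tag{13}$$
By (11), the events $X_n\le(1-\delta)n$ thus contribute at most $C_\delta k^2$ to $\Omega$.

Off these events, use $w(X_n)\le w((1-\delta)n)$ and
$$1-\cos kX_n\le(1+\delta)(1-\cos kn)+C_\delta k^2Y_n^2 .$$
The ratio $w((1-\delta)n)/w(n)$ is bounded and tends to $(1-\delta)^{-s-2}$. Any fixed finite set of indices $n$ contributes $O(k^2)$. Moreover, by (7) and (2),
$$\sum_nw(n)\,\mathbb EY_n^2=\frac1N\sum_{k\in\mathcal B_N}\omega(k)^2\,\mathbb E|\hat u(k)|^2\le C .$$
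Taking $\delta$ small proves (12).

**Step 3: deformations.** Let $\xi$ be $\cos kx$ or $\sin kx$, with $0\ne k\in\frac{2\pi}N\mathbb Z$. Let $\phi_t$ be its flow, acting on every particle. We first check that
$$|D_\xi U|+|D_\xi^2U|\le C_{N,\xi}(1+U).\tag{14}$$
A pair at distance $r$ contributes at most $C_\xi(r|V'(r)|+r^2V''(r))$. This is bounded for $r\ge\frac12$. For $r\le\frac12$, it is bounded by a constant times
$$1+r^2w(r)+r\int_{2r}^1w\le1+CQ_1(r)\le1+CU .$$
Here we used (13), and the fact that some nearest-neighbour gap is at most $r$. This proves (14).

By Gronwall's lemma, $1+U\circ\phi_t\le C_{N,\xi}(1+U)$ for $|t|\le1$. These bounds justify the differentiations under the integral below.

We have $D_\xi^2U=U''[h,h]+D_{\xi\xi'}U$, where $h_j=\xi(x_j)$. The last terms cancel when the cosine and sine cases are added. By translation invariance the two cases have equal expectations. So (3) gives
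$$\mathbb E\,D_\xi^2U=\tfrac N2\,\Omega(k).\tag{15}$$
In Steps 4 and 5 we prove that, for real $B$,
$$(\mathbb E\,D_\xi B)^2\le\frac{N}{2\gamma(\Lambda)}\,\mathbb EB^2,\qquad \Lambda=\Omega(k)+C(k^2+k^4).\tag{16}$$

**Step 4: the classical case.** Change variables by $\phi_t$ and differentiate at $t=0$. This gives $\mathbb ED_\xi B=\mathbb E\sigma B$, where $\sigma=\beta D_\xi U-\sum_j\xi'(x_j)$. By (14) the identity also applies to $B=\sigma$, so
$$\mathbb E\sigma^2=\mathbb ED_\xi\sigma=\tfrac N2(\beta\Omega(k)+k^2).$$
Cauchy–Schwarz gives (16).

**Step 5: the quantum case.** Let $\psi_n$ be a real orthonormal eigenbasis of $H$, with eigenvalues $E_n$ and Gibbs weights $p_n$. At $T=0$, $p_n=\delta_{n0}$. The skew-symmetric operator $A=D_\xi+\frac12\sum_j\xi'(x_j)$ generates the unitary group
$$e^{tA}\psi=(\psi\circ\phi_t)\prod_j\phi_t'(x_j)^{1/2}.$$
This group preserves the form domain, by Step 3.

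Put $\mathcal E(t)=\sum_np_n\langle e^{tA}\psi_n,He^{tA}\psi_n\rangle$. With $a_t=\phi_t'\circ\phi_{-t}$, a change of variables gives
$$\mathcal E(t)=\frac{\hbar^2}2\sum_{n,j}p_n\big\|a_t(x_j)\partial_j\psi_n+\tfrac12a_t'(x_j)\psi_n\big\|^2+\mathbb E\,U\circ\phi_{-t}.$$
By scaling, $a_t(x)$ is a fixed smooth function of $(kt,kx)$, periodic in its second argument. Each derivative therefore costs a factor $O(|k|)$. Step 1 and (15) show that $\mathcal E$ is $C^2$ and $\mathcal E''(0)\le N\Lambda/2$.

On the other hand, unitarity gives
$$\mathcal E(t)+\mathcal E(-t)-2\mathcal E(0)=\sum_{m,n}(p_n-p_m)(E_m-E_n)\,|(e^{tA})_{mn}|^2 .$$
All terms are nonnegative. Dividing by $t^2$ and applying Fatou's lemma, we get
$$\sum_{m,n}(p_n-p_m)(E_m-E_n)A_{mn}^2\le N\Lambda/2.\tag{17}$$

Next, integration by parts gives
$$\mathbb ED_\xi B=-2\sum_np_n\langle B\psi_n,A\psi_n\rangle=\sum_{m,n}(p_m-p_n)A_{mn}B_{mn}.\tag{18}$$
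The sums converge absolutely because the mean kinetic energy is finite.

Let $F=\sum_jf(x_j)$, where $f$ is periodic and $f'=\xi$. Testing the eigenvalue equations against $F\psi_n$ and $F\psi_m$ gives $(E_m-E_n)F_{mn}=-\hbar^2A_{mn}$. In particular, $A_{mn}=0$ if $E_m=E_n$. For the other pairs, define
$$q_{mn}=\frac{2\hbar^2}N\,\frac{p_n-p_m}{E_m-E_n}A_{mn}^2\ge0,\qquad \lambda_{mn}=\frac{(E_m-E_n)^2}{\hbar^2}.$$
Since $\mathbb ED_\xi F=N/2$, formula (18) with $B=F$ says that $\sum q_{mn}=1$. Inequality (17) says that $\sum q_{mn}\lambda_{mn}\le\Lambda$.

Now apply Cauchy–Schwarz to (18), omitting pairs with $p_m=p_n=0$. We use
$$\sum_{m,n}\frac{p_m+p_n}2B_{mn}^2=\mathbb EB^2,\qquad \frac{|p_m-p_n|}{p_m+p_n}=\tanh\frac{\beta|E_m-E_n|}2,$$
where the hyperbolic tangent is read as $1$ at $T=0$. The result is
$$(\mathbb ED_\xi B)^2\le\mathbb EB^2\sum_{m,n}\frac{2(p_m-p_n)^2}{p_m+p_n}A_{mn}^2=\mathbb EB^2\cdot\frac N2\sum_{m,n}\frac{q_{mn}}{\gamma(\lambda_{mn})}.$$
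Since $1/\gamma$ is concave and increasing, Jensen's inequality gives (16).

**Step 6: superposition.** By (12), there is an admissible $\kappa$ with $\Lambda\le\kappa\omega^2$ for $|k|\le\pi$. For $|k|>\pi$ we have $\Lambda\le Ck^4$. So (2) gives $1/\gamma(\Lambda)\le I(k)$.

By (16) and the Riesz representation theorem, there is a unique $\sigma_k\in L^2(P_N)$ representing $B\mapsto\mathbb ED_{e^{ikx}}B$, and $\mathbb E|\sigma_k|^2\le NI(k)$. Translation invariance gives $\sigma_0=0$. With uniqueness, it also gives $\sigma_k(\mathcal X+t)=e^{ikt}\sigma_k(\mathcal X)$. The $\sigma_k$ are therefore orthogonal, and $\sigma_\xi=\sum_k\xi_k\sigma_k$ satisfies (10). ∎

From now on, $\kappa$ is the maximum of the functions in Propositions 5 and 7.

## 5. Proof of Theorem 1

### The crystal

In case (a), (1) gives $G(k)\le C|k|^{-\alpha}$ with $\alpha<1$. So the measures $\frac1N\sum_{k\in\mathcal B_N}G(k)\delta_k$ converge weakly to $G\,dk/2\pi$. By (7), and by (5) in each sector, all moments of $u_0$ are bounded uniformly in $N$.

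Pass to a further subsequence along which $(\theta,(u_j)_{j\in\mathbb Z})$ converges in law. In the limit, $\theta$ is uniform and independent of $u$. The sequence $u$ is stationary and centered, and its spectral measure is at most $C_0G\,dk/2\pi$.

The Riemann–Lebesgue lemma gives $\mathbb Eu_0u_n\to0$. The spectral measure has no atom at $0$, so the ergodic theorem gives
$$\frac1n\sum_{j=1}^nu_j\to0\quad\text{almost surely}.\tag{19}$$
By Chebyshev's inequality, the probability that some particle with label $|j|>M$ lies in a fixed interval is $O(1/M)$, uniformly in $N$. Hence $P$ is the law of $\{j+\theta+u_j\}$.

Fix any $L$, and let $y_1\le y_2\le\dots$ be the points to the right of $L$. Then $y_j=x_{J+j}$ for a random integer $J$. By (19),
$$\lim_{n\to\infty}\frac1n\sum_{j=1}^n(y_j-j)=\theta\pmod1.$$
So $\theta$ is tail-measurable. The laws $P^\theta$ at fixed $\theta$ are translates of one another and satisfy $P^{\theta+1}=P^\theta$. The last display shows that they are mutually singular for distinct $\theta$ modulo $1$.

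Finally, let $\bar u_j=\frac1m\sum_{l=1}^mu_{j+l}$. Then $|O_{N,m}|\ge\frac1N\sum_j\cos(2\pi\bar u_j)$, so $\mathbb E|O_{N,m}|\ge1-2\pi^2\mathbb E\bar u_0^2$. By (7),
$$\liminf_N\mathbb E|O_{N,m}|\ge1-\pi C_0\int_{-\pi}^\pi\Big|\frac1m\sum_{l=1}^me^{ikl}\Big|^2G(k)\,dk.$$
By dominated convergence, the integral tends to $0$ as $m\to\infty$. For $m=1$, it also tends to $0$ when $v$ is multiplied by a constant tending to infinity, while $C_0$ is unchanged. This proves (a).

### Absence of a crystal

A *cylinder function* is a function
$$B=\varphi\Big(\sum_{x\in\mathcal X}f_1(x),\dots,\sum_{x\in\mathcal X}f_l(x)\Big),$$
with $f_i\in C_c^\infty(\mathbb R)$ and $\varphi$ smooth and bounded with bounded derivatives. These functions are dense in $L^2(P)$. The function $D_\xi B$ is continuous and is bounded by a multiple of a local count.

Take $\xi\in C_c^\infty(\mathbb R)$ and apply (10) to its periodization. Lemma 6 lets us pass to the limit:
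$$|\mathbb E_PD_\xi B|^2\le\mathcal I(\xi)\,\mathbb E_P|B|^2,\qquad \mathcal I(\xi)=\frac1{2\pi}\int_{\mathbb R}|\hat\xi(k)|^2I(k)\,dk .$$

Let $\Phi\in L^2(P)$ be tail-measurable. Approximate it in $L^2$ by cylinder functions $\Phi_n$ that depend only on points outside $\operatorname{supp}\xi$. Then $D_\xi(\Phi_nB)=\Phi_nD_\xi B$, and in the limit
$$|\mathbb E_P\,\Phi D_\xi B|^2\le\mathcal I(\xi)\,\mathbb E_P|\Phi B|^2.\tag{20}$$

In case (b), (1) gives $I(k)\le C|k|\sqrt{\log(2\pi/|k|)}$ for $|k|\le\pi$. Choose $\zeta\in C_c^\infty$ equal to $1$ on $[-1,1]$, and set
$$\xi^{(m)}(x)=\frac1m\sum_{l=m+1}^{2m}\zeta(2^{-l}x).$$
Then $\xi^{(m)}=1$ on $[-2^m,2^m]$, and $|\hat\xi^{(m)}(k)|\le\frac Cm\min(4^m,|k|^{-1},|k|^{-4})$. It follows that $\mathcal I(\xi^{(m)})\le Cm^{-1/2}$.

Letting $m\to\infty$ in (20) gives $\mathbb E_P\,\Phi D_1B=0$ for every cylinder function $B$, where $D_1$ generates translations. Applied to the translates of $B$, this shows that $\mathbb E_P[\Phi(\mathcal X)B(\mathcal X+t)]$ is constant in $t$. By stationarity and density, $\Phi$ is translation invariant.

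Now suppose $\Phi\in L^2(P)$ satisfies $\Phi(\mathcal X+t)=e^{iqt}\Phi(\mathcal X)$. If a cylinder function $B$ approximates $\Phi$, then $e^{-iqt}B(\mathcal X+t)$ approximates it equally well, for arbitrarily large $t$. So $\Phi$ is tail-measurable, and hence invariant. Thus $q=0$ or $\Phi=0$. ∎

## 6. Proof of Theorem 2

**Upper bound.** Let $\mathcal D_\kappa$ be defined like $\mathcal D$, with $\kappa G$ in place of $G$. For integer $R$, (7), (8) and (9) give
$$\operatorname{Var}_P\mathcal N_R\le(1+\varepsilon)\mathcal D_\kappa(R)+C_\varepsilon.\tag{21}$$
The Riemann sums converge because $(1-\cos kR)G(k)$ is bounded, by (2).

The function $\sqrt{\mathcal D(R)}$ is a weighted $L^2$ norm of $1-e^{ikR}$. It is therefore even, subadditive and locally bounded. Rounding $R$ changes both $\sqrt{\mathcal D(R)}$ and the standard deviation of $\mathcal N_R$ by $O(1)$, so it suffices to treat integer $R$.

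In case (a), $\mathcal D_\kappa$ is bounded and we are done. In case (b), $d:=\mathcal D(R)\to\infty$ and $\mathcal D_\kappa(R)\le Cd$. If also $s\le1$, then $\mathcal D_\kappa(R)\sim d$, because $\kappa(0)=1$ and frequencies away from $0$ contribute $O(1)$.

**Lower bound.** Fix a smooth probability density $\chi$ supported in $[-1,1]$. For $\ell\ge1$, put $\chi_\ell=\ell^{-1}\chi(\cdot/\ell)$ and
$$F=\sum_{x\in\mathcal X}(1_{(0,R]}*\chi_\ell)(x)-R,\qquad M_y=\sum_{x\in\mathcal X}\chi_\ell(x-y).$$
Uniformly in $N$, $R$ and $y$,
$$\|F-(\mathcal N_R-R)\|_2\le C_\ell,\qquad \mathbb EM_y=1,\qquad \|M_y-1\|_2\le C\ell^{-1/2}.\tag{22}$$
The first bound follows from Lemma 6. For the last, integrate by parts and use $\|\chi_\ell'\|_1\le C/\ell$ together with $\operatorname{Var}\mathcal N_r\le C(1+r)$, which follows from (8) and (9).

We work under $P_N$. Below, $o(\cdot)$ refers to first letting $N\to\infty$ along the subsequence defining $P$, and then $R\to\infty$, with $\ell$ fixed. Choose
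$$\xi(x)=\frac1N\sum_{k\in\mathcal B_N}G(k)\big(e^{ikx}-e^{ik(x-R)}\big),\qquad \sigma=\sigma_\xi .$$
Both are real. By (10),
$$\mathbb E\sigma^2\le\mathcal D_\kappa(R)+o(1).\tag{23}$$

As $N\to\infty$, $\xi(x)$ converges locally uniformly to $\frac12(\mathcal D(x-R)-\mathcal D(x))$. By subadditivity of $\sqrt{\mathcal D}$, this limit is $d/2+O_\ell(\sqrt d)$ for $|x|\le\ell$, and $-d/2+O_\ell(\sqrt d)$ for $|x-R|\le\ell$. Since
$$D_\xi F=\sum_{x\in\mathcal X}\xi(x)\big(\chi_\ell(x)-\chi_\ell(x-R)\big),$$
we obtain
$$\Big\|\frac{D_\xi F}d-\frac{M_0+M_R}2\Big\|_1=o(1).\tag{24}$$
In particular, $\mathbb E\sigma F=\mathbb ED_\xi F=d+o(d)$. Cauchy–Schwarz and (23) give
$$\mathbb EF^2\ge(1-o(1))\,\frac{d^2}{\mathcal D_\kappa(R)}.$$
With (21) and (22), this proves $\operatorname{Var}_P\mathcal N_R\asymp d$. It also proves $\operatorname{Var}_P\mathcal N_R\sim d$ when $s\le1$.

**Central limit theorem.** Let $s\le1$. The bounds now match, so
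$$\mathbb E(F-\sigma)^2=\mathbb EF^2-2\mathbb E\sigma F+\mathbb E\sigma^2=o(d).$$
Put $Z=F/\sqrt d$ and $\varphi(t)=\mathbb Ee^{itZ}$. By (10), (24) and (22), uniformly for bounded $t$,
$$\varphi'(t)=\frac i{\sqrt d}\,\mathbb E\,\sigma e^{itZ}+o(1)=-t\,\mathbb E\Big[\frac{D_\xi F}d\,e^{itZ}\Big]+o(1)=-t\varphi(t)+O(\ell^{-1/2})+o(1).$$
Integrating gives $\varphi(t)=e^{-t^2/2}+O(\ell^{-1/2})+o(1)$. By (22), the same estimate holds for the characteristic function of $(\mathcal N_R-R)/\sqrt d$ under $P$. That variable does not depend on $\ell$, so letting $\ell\to\infty$ completes the proof. ∎
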